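# Bounds on rectangular Kronecker coefficients of arbitrary shape

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pak and Panova bounded the Kronecker coefficients $g(\lambda,m^\ell,m^\ell)$ from below for $\lambda$ with two rows. We extend their theorem to all $\lambda$ with at most $c\ell^2$ rows, and to all $\lambda$ when $m=\ell$. Up to constant factors, the logarithm of the coefficient is an explicit sum over hooks. For squares we also find the base of the exponent outside two critical scales.

## 1. Introduction

The *Kronecker coefficient* $g(\lambda,\mu,\nu)$ is the multiplicity of the irreducible character $\chi^\lambda$ of $S_n$ in $\chi^\mu\otimes\chi^\nu$. These numbers are easy to define and hard to estimate. The *rectangular* coefficients $g(\lambda,m^\ell,m^\ell)$ are a basic test case, since they count semi-invariants of matrices and arise in Geometric Complexity Theory.

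Pak and Panova [PP] gave two lower bounds for them. The first is a character value. It applies to squares and never exceeds $e^{O(m\log m)}$. The second concerns two-row shapes: for $m\ge\ell\ge8$, $n=\ell m$ and $2\le k\le n/2$,
$$g\bigl((n-k,k),m^\ell,m^\ell\bigr)\ \ge\ A\,2^{\sqrt t}\,t^{-9/4},\qquad t=\min\{2k,\ell^2\},\tag{1.1}$$
where $A>0$ is a constant. They raised the problem of estimating the coefficient for general $\lambda$.

Melczer, Panova and Pemantle [MPP] later found the asymptotics in (1.1) for $\ell\asymp m$ and $k\asymp n$, away from the center. Slonim [Slo] found the asymptotics for three equal squares. For general shapes, previous work concerns stability [Man] and nonvanishing [BCI, IP, Zhao].

Our main result determines the order of the exponent. Let $\lambda\vdash n=\ell m$, $\bar\lambda=(\lambda_2,\lambda_3,\ldots)$ and $k=|\bar\lambda|\ge1$. Let $\lambda^\circ$ be $\bar\lambda$ with its first row or first column deleted, whichever is longer (the row in case of a tie). Define
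$$\Lambda(\lambda)=\sqrt s\,\log\frac{2k}{s}+\sum_{u\in\lambda^\circ}\log\Bigl(1+\frac s{h_u}\Bigr),\qquad s=\min\{k,\ell^2\},$$
where $h_u$ is the hook length. Call $\lambda$ *exceptional* if $\bar\lambda$ lies in
$$\mathcal X=\{(1),\,(1^2),\,(1^4),\,(1^6),\,(2,1),\,(3,1)\}.$$
For exceptional $\lambda$ the coefficient is zero [IP].

**Theorem 1.1.** *There are universal constants $c,C,\ell_0>0$ with the following property. Let $m\ge\ell\ge\ell_0$, let $\lambda\vdash\ell m$ be non-exceptional, and suppose that*

*(a) $\lambda'_1\le c\,\ell^2$, or  (b) $m=\ell$ and $\lambda_1'\le\lambda_1$.*

*Then*
$$\tfrac12\,e^{c\Lambda(\lambda)}\ \le\ g(\lambda,m^\ell,m^\ell)\ \le\ e^{C\Lambda(\lambda)}.$$

The range in (a) is optimal up to the constant, since the coefficient vanishes for $\lambda_1'>\ell^2$. Case (b) covers all shapes, since for a square the coefficient is unchanged when $\lambda$ is conjugated. For large $m$, it is a quantitative form of the nonvanishing conjectured in [Zhao].

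For squares we can usually give the base of the exponent as well. Write $f^\nu=\chi^\nu(1)$.

**Theorem 1.2.** *Let $m\to\infty$, let $\lambda\vdash n=m^2$ be non-exceptional with $\lambda_1'\le\lambda_1$, and put $g=g(\lambda,m^m,m^m)$. Then*
$$\log 2g\ \asymp\ \sqrt k+\log f^{\bar\lambda}.$$
*If $(\log f^{\bar\lambda})/\sqrt k\to\infty$, and $(\log f^{\bar\lambda})/n$ tends to $0$ or to $\infty$, then $\log g\sim\log f^{\bar\lambda}$.*

When the first row is long, there is an asymptotic formula. Let $\bar g(\nu)$ be the multiplicity of $\chi^\nu$ in the conjugation action on derangements. Manivel [Man] proved that $g(\lambda,m^\ell,m^\ell)=\bar g(\bar\lambda)$ for $k\le\ell\le m$. We show that this holds asymptotically up to $k\approx\ell^2/4$.

**Theorem 1.3.** *Fix $\varepsilon>0$. Let $k\to\infty$, with $m\ge\ell\ge(2+\varepsilon)\sqrt k$ and $|\lambda^\circ|\ge k^{4/5}$. Then*
$$g(\lambda,m^\ell,m^\ell)\ \sim\ \bar g(\bar\lambda)\ \ge\ f^{\bar\lambda}/2k .$$
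*If all rows and columns of $\bar\lambda$ have length $o(k)$, then $g(\lambda,m^\ell,m^\ell)\sim f^{\bar\lambda}/e$. The constant $2$ in the hypothesis cannot be decreased.*

Finally, the Durfee square bound in [PP, Cor. 1.4] extends from $\nu=(k)$ to general $\nu$.

**Corollary 1.4.** *Let $\mu\vdash n$ have Durfee square of size $d\ge\ell_0$. Let $\nu\vdash k<d^2/2$ and $\nu\notin\mathcal X$. Then, for a universal $c>0$,*
$$g\bigl((n-k,\nu),\mu,\mu\bigr)\ \ge\ \tfrac12\bigl(e^{\sqrt k}f^\nu\bigr)^c .$$

Section 2 contains notation and the upper bound. We then treat three kinds of shapes: those with a long first row (Section 3), those with no long row or column (Section 4), and those with several long rows of nearly equal length (Section 5). In Section 6 we cut a general shape into such pieces. Section 7 contains final remarks.

## 2. Definitions and basic results

### 2.1. Partitions and hooks

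We follow [Mac], and write $\mathsf h_i,\mathsf e_i,p_i$ for the complete, elementary and power sum symmetric functions. We write $x\lesssim y$ for $x=O(y)$. A *line* is a row or a column. Let $L(\nu)=\max\{\nu_1,\nu_1'\}$, and let $\nu^-$ be $\nu$ with its longest line deleted, so that $\lambda^\circ=(\bar\lambda)^-$. Put
$$E_s(\kappa)=\sum_{u\in\kappa}\log(1+s/h_u).$$

We regard a partition as the multiset of its columns, so that $\sigma+\pi$ is a union. When columns are inserted, the hook of each old cell can only grow, while the hook of the $i$-th cell from the right in a row can only shrink. Hence
$$E_s(\sigma)\ \le\ E_s(\sigma+\pi)\ \le\ E_s(\sigma)+E_s(\pi).\tag{2.1}$$
Also $E_{\theta s}\ge\theta E_s$ for $\theta\le1$. Hooks along a line are distinct, so $x$ cells of one line contribute to $E_s$ at most
$$\sum_{i\le x}\log(1+s/i)=\log\binom{s+x}{x},\quad\text{which is at most } 2s \text{ if } x\le s.\tag{2.2}$$

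Any $q$ integers have a nonempty subset with sum divisible by $q$. Thus from any set of columns we can discard fewer than $q$ and leave a size divisible by $q$. We call this *trimming modulo $q$*.

Roichman [Roi] proved that for $\nu\vdash k\ge5$ and a permutation $w$ moving $r$ points, $|\chi^\nu(w)|\le f^\nu\max\{L(\nu)/k,\,q_0\}^{br}$, with absolute constants $b>0$ and $q_0<1$. With $j=|\nu^-|$, this gives an absolute $c_0>0$ such that
$$|\chi^\nu(w)|\le f^\nu e^{-c_0rj/k}.\tag{2.3}$$

**Lemma 2.1.** *For $\nu\vdash k\ge5$ and $j=|\nu^-|$, we have $E_k(\nu^-)-3j\le\log f^\nu\le E_k(\nu^-)$ and $\log f^\nu\ge c_0j/2$. In particular, $\log f^\nu\asymp E_k(\nu^-)$.*

*Proof.* The product of the hooks in the longest line lies between $(k-j)!$ and $(k-j)!\,e^j$. Also $(k/e)^j\le k!/(k-j)!\le k^j$. The hook-length formula now gives the first claim. For the second, apply (2.3) to the cycle type given by the principal hooks of $\nu$. There $\chi^\nu=\pm1$ and $r\ge k-1$. ∎

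### 2.2. Kronecker coefficients

Write $G(\lambda;a,b)=g(\lambda,b^a,b^a)$. This is symmetric in $a,b$, and $G(\lambda;a,a)=G(\lambda';a,a)$.

A *semi-invariant of width $b$* is a polynomial $\phi$ in $a\times a$ matrices $X_1,X_2,\ldots$ with $\phi(PX_iQ)=\det(PQ)^b\phi(X_i)$. By Schur–Weyl duality, $G(\lambda;a,b)$ is the dimension of the space of *highest weight vectors* of weight $\lambda$ among them. These have degree $\lambda_i$ in $X_i$ and are invariant under $X_j\mapsto X_j+tX_i$ for $i<j$. Multiplying them gives the *monotonicity property* [Man]:
$$G(\lambda+\pi;a,b+b')\ge G(\lambda;a,b)\quad\text{if }\ G(\pi;a,b')>0.\tag{2.4}$$

Let $R=b^a$ and $n=ab$. The restriction of $\chi^R$ to $S_{n-r}\times S_r$ pairs each $\alpha\subseteq R$ of size $r$ with its complement. Therefore $\langle s_R*s_R,\mathsf h_{n-r}\phi\rangle=\sum_{\alpha\subseteq R}\langle s_\alpha*s_\alpha,\phi\rangle$ for $\phi$ of degree $r$. Put
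$$\mathcal E_\pm=\sum_i(\pm1)^i\mathsf e_i,\qquad\mathcal S=\sum_\alpha s_\alpha*s_\alpha=\prod_i(1-p_i)^{-1}.$$
The Jacobi–Trudi expansion
$$s_{(x,\nu)}=\sum_i(-1)^i\,\mathsf h_{x+i}\,s_{\nu/1^i}\tag{2.5}$$
then gives, for $\nu\vdash k$,
$$G((n-k,\nu);a,b)=\Bigl\langle s_\nu,\ \mathcal E_-\sum_{\alpha\subseteq R}s_\alpha*s_\alpha\Bigr\rangle.\tag{2.6}$$
By (2.4) this is nondecreasing in $a$ and $b$. For $a,b\ge k$ it equals
$$\bar g(\nu)=\langle s_\nu,F\rangle,\qquad F=\mathcal E_-\mathcal S=\prod_i\frac{e^{-p_i/i}}{1-p_i}.$$
Ikenmeyer and Panova [IP] proved that $\bar g(\nu)=0$ if and only if $\nu\in\mathcal X$. We abbreviate $G_d[\nu]=G((d^2-k,\nu);d,d)$.

### 2.3. The upper bound

Let $\mathrm P(k,\ell)$ be the number of partitions of $k$ into at most $\ell$ parts. It is always $e^{O(\sqrt k)}$, and it is at most $\binom{2k}{\ell}/\ell!$ for $k\ge\ell^2$. Thus $\log \mathrm P(k,\ell)\lesssim\sqrt s\log(2k/s)$.

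Since $s_\lambda$ occurs in $\mathsf h_{n-k}s_{\bar\lambda}$, we have
$$G(\lambda;\ell,m)\le\sum_{\alpha\vdash k,\ \alpha_1'\le\ell}g(\bar\lambda,\alpha,\alpha)\le \mathrm P(k,\ell)\,f^{\bar\lambda}\le \mathrm P(k,\ell)\,e^{E_k(\lambda^\circ)}.\tag{2.7}$$

The sum in (2.7) is also the dimension of the $GL_\ell$-invariants in the Schur module $S_{\bar\lambda}(\mathfrak{gl}_\ell)$. This module embeds in the tensor product of $M=S_{\lambda^\circ}(\mathfrak{gl}_\ell)$ with a symmetric or exterior power of $\mathfrak{gl}_\ell$. That power is a sum of at most $\mathrm P(k,\ell)$ modules $V_\beta\otimes V_\gamma^*$, and $\dim\operatorname{Hom}_{GL_\ell}(V_\gamma,V_\beta\otimes M)\le\dim M$. By the hook-content formula,
$$\dim M\le\prod_{u\in\lambda^\circ}\frac{\ell^2+\operatorname{arm}(u)}{h_u}\le e^{E_{\ell^2}(\lambda^\circ)}.$$
Together with (2.7), this proves the upper bound in Theorem 1.1.

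## 3. Shapes with a long first row

### 3.1. Distance to the stable value

For $y>0$, let $\gamma_i=(e^{iy}-1)(1-e^{-iy})/i$ and
$$F_y=\mathcal E_+\,\mathcal S\,\exp\sum_i\frac{\gamma_i\,p_i}{1-p_i}.$$
We will use that
$$\sum_i\frac{\gamma_i}{e^{2iy}-1}\le\sum_iye^{-iy}\le1.\tag{3.1}$$

**Lemma 3.1.** *The series $F_y$ is Schur positive, and whenever $G_d[\nu]$ is defined,*
$$0\le\bar g(\nu)-G_d[\nu]\le2y^{-1}e^{-yd}\langle s_\nu,F_y\rangle .$$

*Proof.* Let $z=e^y$. The Macdonald operator at $q=t$ (see [Mac, Ch. VI], [GHT]) is
$$D=[u^0]\ \exp\Bigl(\sum_i(1-z^{-i})\,p_iu^i/i\Bigr)\exp\Bigl(\sum_i(z^i-1)\,u^{-i}\,\partial/\partial p_i\Bigr).$$
It satisfies $Ds_\alpha=w_\alpha s_\alpha$, where $w_\alpha=1+\gamma_1\sum_{(i,j)\in\alpha}z^{j-i}$.

The coefficient of $p_\rho$ in $\sum w_\alpha\,s_\alpha*s_\alpha$ is $\sum w_\alpha\chi^\alpha(\rho)^2/z_\rho$. This is the diagonal entry of $D$ at $p_\rho$, which equals $\prod_i\sum_r\binom{m_i}{r}\gamma_i^r/r!$ for $\rho=1^{m_1}2^{m_2}\cdots$. Summing over $\rho$ gives
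$$F_y=\mathcal E_+\sum_\alpha w_\alpha\,s_\alpha*s_\alpha.$$
All $w_\alpha$ are positive, and $w_\alpha\ge ye^{yd}$ if $\alpha_1>d$. If $\alpha\not\subseteq d^d$, this applies to $\alpha$ or $\alpha'$, and these have the same Kronecker square. The lemma now follows from (2.6), on replacing $\mathcal E_-$ by $\mathcal E_+$ in the error. ∎

### 3.2. Proof of Theorem 1.3

Let $\nu=\bar\lambda$ and $y=c_0k^{-1/5}/2$. By (2.3), $|\chi^\nu(w)|\le f^\nu e^{-2yr}$ when $w$ moves $r$ points.

Replace the coefficients of $F_y$ in the $p_i$ by their absolute values. For any $q<1$, the ratio $\langle s_\nu,F_y\rangle/f^\nu$ is at most $q^{-k}$ times the value of the new series at $p_1=q$ and $p_i=e^{-2iy}$, $i\ge2$. By (3.1), the factors with $i\ge2$ contribute $e^{O(1/y)}$. For $q=e^{-y/\sqrt k}$, the remaining part is
$$q^{-k}\,\frac{e^q}{1-q}\,\exp\frac{\gamma_1q}{1-q}=\exp\bigl((2+o(1))\,y\sqrt k\bigr).$$
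Here $y\sqrt k\asymp k^{3/10}$ and $1/y\asymp k^{1/5}$. So Lemma 3.1 gives $\bar g(\nu)-G_\ell[\nu]\le f^\nu\exp(-k^{1/4})$ for large $k$.

The $k$-cycles alone show that $\bar g(\nu)$ is at least the average of $\chi^\nu$ over the group generated by a $k$-cycle. This average is at least $f^\nu(1/k-e^{-2yk})\ge f^\nu/2k$. Since $G_\ell[\nu]\le G(\lambda;\ell,m)\le\bar g(\nu)$, the first claim follows.

The coefficient of $p_\rho$ in $F$ is $\prod_i\sum_{r\le m_i}(-1/i)^r/r!$. It lies in $[0,1]$, and tends to $1/e$ for $\rho=1^k$. If $L(\nu)=o(k)$, then $\chi^\nu(w)/f^\nu\to0$ for each fixed $w\neq1$ [VK]. By (2.3) and dominated convergence, $\bar g(\nu)\sim f^\nu/e$.

Finally, suppose $\ell\le(2-\varepsilon)\sqrt k$. By (2.7) and the limit shape theorem [LS],
$$\sum_{\nu\vdash k} f^\nu\,G((n-k,\nu);\ell,m)\le\sum_{\alpha\vdash k,\ \alpha_1'\le\ell}(f^\alpha)^2=o(k!).$$
So the coefficient is $o(f^\nu)$ for almost all $\nu$ in the Plancherel measure. ∎

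### 3.3. A second long line

When $\nu$ itself is dominated by one line, we average over the length of that line.

**Lemma 3.2.** *Fix $0<\varepsilon<1/20$. Let $\nu\vdash k$ with $k$ large and $|\nu^-|<k^{4/5}$, and let $d=\lceil k^{(1-\varepsilon)/2}\rceil$. One can shorten the longest line of $\nu$ to obtain $\nu^*$ with $|\nu^*|\le d^2/2$, such that*
$$G_d[\nu^*]\ge\tfrac34\,\bar g(\nu^*)>0,\qquad\log\bar g(\nu^*)\ge(1-11\varepsilon)\log f^\nu-o(\sqrt k).$$

*Proof.* Let $j=|\nu^-|$. If $j<k^{1/2-\varepsilon}$, then $\log f^\nu=o(\sqrt k)$, and we take $|\nu^*|=d$.

Otherwise put $\eta=jk^{2\varepsilon-1}$, $q=1-\eta$ and $y=\eta/2$. Then $\eta\to0$ and $1/\eta\le j$. If the longest line is a row, let $\kappa=\nu^-$. If it is a column, conjugate all shapes and apply the involution $\omega$ to $F$ and $F_y$. This only changes the signs of the even power sums, which we indicate by $\pm$. Define
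$$\Sigma(\Phi)=\sum_{x\ge j}q^x\langle s_{(x,\kappa)},\Phi\rangle,\qquad\Phi\in\{F,F_y\}.$$
By (2.5), the same sum over all integers $x$ equals
$$\Bigl\langle s_\kappa,\ \Phi\big|_{p_i\mapsto p_i+q^i}\cdot\exp\Bigl(-\sum_i q^{-i}p_i/i\Bigr)\Bigr\rangle.\tag{3.2}$$
The added terms $-j\le x<j$ have degree below $2j$. By (2.5) they total at most $e^{O(j)}f^\kappa=o(f^\kappa\eta^{-j})$.

In (3.2), substitute $p_i\mapsto\eta^ip_i$, which multiplies the result by $\eta^j$. First let $\Phi=F$. The constant term $Z$ of the series is $\prod_{i\ge2}(1-q^i)^{-1}$ or $\prod_{i\ge1}(1+q^{2i+1})$, so $1\le Z\le e^{O(1/\eta)}$. After division by $Z$, the factor in $p_1$ is
$$e^{-\eta(1+1/q)p_1}/(1-p_1),$$
and all its coefficients are $1+O(\eta)$. For $i\ge2$, the nonconstant coefficients of the factor in $p_i$ have absolute sum $O((2\eta)^{i-1})$, because $1\mp q^i\ge\eta$. Since $|\chi^\kappa|\le f^\kappa$, we obtain
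$$\Sigma(F)\sim Zf^\kappa\eta^{-j}.\tag{3.3}$$

For $\Phi=F_y$, bound the degree $j$ coefficients by evaluating a majorant at $p_i=(1-\beta)^i$, where $\beta=\sqrt{\eta/j}$. The factor coming from $F$ gives $O(Z/\beta)$, and $\mathcal E_+/\mathcal E_-$ gives $O(\eta^{-2})$. The exponential gives $O(e^{\eta/\beta})$, by (3.1) and $\gamma_1\le\eta^2$. Also $(1-\beta)^{-j}\le e^{2\beta j}$. Hence
$$\Sigma(F_y)\le k^{O(1)}e^{3\sqrt{\eta j}}\,\Sigma(F).$$
Since $\eta d\ge k^{\varepsilon/2}\sqrt{\eta j}$ and $\eta j\ge1$, we get $2y^{-1}e^{-yd}\,\Sigma(F_y)=o(\Sigma(F))$.

Now apply (3.3) with $\sqrt q$ in place of $q$. It shows that the terms with $x>d^2/4$ form a fraction at most $e^{O(j)-\eta d^2/8}=o(1)$ of $\Sigma(F)$. By Lemma 3.1, almost all of $\Sigma(F)$ therefore comes from shapes $\nu^*$ with $j\le x\le d^2/4$ and $G_d[\nu^*]\ge\frac34\bar g(\nu^*)$. One of them satisfies
$$\bar g(\nu^*)\ge f^\kappa\eta^{-j}/k\ge f^\nu e^{-j}k^{-2\varepsilon j-1},$$
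because $f^\nu\le\binom kjf^\kappa$. Finally, $\log f^\nu\ge j(\frac15\log k-3)$ by Lemma 2.1. ∎

**Proposition 3.3.** *There are constants $c_1>0$ and $C_1\ge5$ such that for $\nu\vdash k$, $\nu\notin\mathcal X$ and $a\ge C_1\sqrt k$, we have $G_a[\nu]\ge1$. Moreover, uniformly as $k\to\infty$,*
$$\log G_a[\nu]\ge\max\bigl\{c_1\sqrt k,\ (1-o(1))\log f^\nu\bigr\}.$$

*Proof.* For bounded $k$, take $C_1$ so large that $G_a[\nu]=\bar g(\nu)$. For $|\nu^-|\ge k^{4/5}$, use Theorem 1.3 and Lemma 2.1. Otherwise take $\nu^*$ and $d=o(\sqrt k)$ from Lemma 3.2, where $\varepsilon$ is arbitrarily small. Put $x=k-|\nu^*|\sim k$ and $r=\lceil2\sqrt k\rceil$.

If the longest line is a row, then $G_{2r}[\nu]\ge\max\{G_r[\nu^*],G_r[(x)]\}$ by (2.4), and (1.1) finishes the proof.

Suppose it is a column, and let $v=r+d$. Consider conjugation invariant multilinear forms $\phi$ on $\mathfrak{gl}_v/\mathbb CI\simeq\mathfrak{sl}_v$. Say that $\phi$ has width $b$ if $\det(X)^b\phi(X^{-1}Y_1,\ldots,X^{-1}Y_k)$ is a polynomial. Widths add under products. By §2.2 with $X_1=X$, the multiplicity of $\chi^\nu$ in the forms of width $b$ is $G((vb-k,\nu);v,b)$. Evaluate the forms on traceless matrices $\Psi_1,\Psi_2,\ldots$ with anticommuting entries. The same multiplicity then counts highest weight vectors of weight $\nu'$.

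For the weight $(\nu^*)'$, these vectors form a space of dimension at most $\bar g(\nu^*)$. Those of width $d$ form a subspace of dimension at least $\frac34\bar g(\nu^*)$. Restriction to $\mathfrak{sl}_d$ is onto, since invariants are polynomials in traces, so its kernel has dimension at most $\frac14\bar g(\nu^*)$. We thus find at least $\frac12\bar g(\nu^*)$ vectors $u$ of width $d$ with independent restrictions.

For $S\subseteq[d,r)$ with $\sum_{i\in S}(2i+1)=x$, let
$$\phi_S=\prod_{i\in S}\operatorname{tr}\Psi_1^{2i+1}.$$
This alternating form has width $v$, by Jacobi's formula for the minors of the inverse of the map $Y\mapsto XY$. So $\phi_Su$ is a highest weight vector of weight $\nu'$ and width $v+d$.

We claim that these products are independent. Put $\Psi_1=\Theta\oplus\Psi_1'$ and $\Psi_i=0\oplus\Psi_i'$ for $i>1$, with traceless blocks of sizes $r$ and $d$. Recall that $(\Psi_1')^{2d}=0$, and that $\operatorname{tr}\Theta^3,\operatorname{tr}\Theta^5,\ldots,\operatorname{tr}\Theta^{2r-1}$ freely generate an exterior algebra [Kos]. The part of $\phi_Su$ of degree $x$ in $\Theta$ is therefore $\phi_S(\Theta)\,u(\Psi')$, and the claim follows.

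It remains to count the sets $S$. Choose $S\cap[d,\sqrt k/2)$ freely. The sum still needed lies in $[k/2,k]$. The $t$-element subsets of $[\sqrt k/2,r)$ realize every sum of the parity of $t$ between the two extremes, and for $t\sim0.3\sqrt k$ this range contains $[k/2,k]$. Hence $G_{v+d}[\nu]\ge2^{\sqrt k/3}\,\bar g(\nu^*)$ for large $k$. ∎

## 4. Shapes without long lines

### 4.1. A zero-free region

**Lemma 4.1.** *There is $\rho>0$ with the following property. If $L(\lambda)\le L$ and $|t_i|\le L(\rho/L)^i$ for all $i\ge1$, then $s_\lambda\ne0$ at $p_1=1+t_1$ and $p_i=t_i$, $i\ge2$.*

*Proof.* Let $\eta=8\rho$ and $\xi(u)=\sum t_iu^i/i$. For $|u|\le L/\eta$ we have $|e^{\xi(u)}|\ge(7/8)^L$. The terms of $e^{\xi(u)}$ of degree above $2L$ total at most $\sum_{r>2L}2^{L+r}8^{-r}\le8^{-L}$. So the Taylor polynomial of degree $2L$ has the form $\prod_{j\le2L}(1-a_ju)$ with $|a_j|\le\eta/L$.

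Let $\tau_j(x)$ be the value of $s_\lambda$ under the specialization
$$\sum_r\mathsf h_ru^r=e^{xu}\prod_{i\le j}(1-a_iu).$$
Since $s_\lambda$ involves only the $\mathsf h_r$ with $r<2L$, we must show that $\tau_{2L}(1)\neq0$. We bound it away from zero uniformly in the $a_j$, so we may assume that they are distinct and nonzero.

Let $\phi_i=x^{\lambda_{L+1-i}+i-1}$ for $i\le L$, and $\phi_{L+j}=e^{x/a_j}$. In terms of Wronskians, define
$$D_i\phi=\operatorname{Wr}(\phi_1,\ldots,\phi_i,\phi)/\operatorname{Wr}(\phi_1,\ldots,\phi_i).$$
Then $D_{i+1}=\bigl(\partial_x-(\log D_i\phi_{i+1})'\bigr)D_i$. Write
$$D_ie^{x/z}=z^{-i}e^{x/z}\,e^{LU_i(x,z)}\prod_{j\le i-L}(1-z/a_j).$$
By the Jacobi–Trudi identity, $\tau_j$ is a fixed multiple of the Wronskian of the $L$ functions $\prod_{t\le j}(1-a_t\partial_x)\phi_i$, $i\le L$. It follows that
$$\tau_{j+1}/\tau_j=\exp\bigl(LU_{L+j}(x,a_{j+1})\bigr).$$
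As $\tau_0(1)>0$, it suffices to show that the $U_i(1,z)$ are well defined and bounded for $|z|\le2\eta/L$.

We have $U_0=0$ and $U_{i+1}=U_i+L^{-1}\log(1+W_i)$, where
$$W_i=LzU_i'-\frac{z\lambda_{L-i}}{x}\quad(i<L),\qquad W_i=-Laz\,\frac{U_i'(x,z)-U_i'(x,a)}{z-a}\quad(i\ge L).$$
Here $a=a_{i+1-L}$, and primes denote $\partial_x$. Expand in $y=x-1$, and measure the coefficients by the supremum norm on $|z|\le2\eta/L$. By the maximum principle, if a series $\mathcal U(y)$ majorizes $U_i$, then $4\eta\bigl(\frac1{1-y}+\mathcal U'\bigr)$ majorizes $W_i$.

Let $B(v)=-\log(1-v)$. By the Cauchy–Kovalevskaya theorem, the problem
$$\partial_t\,\mathcal U=B\Bigl(\tfrac12\bigl(\tfrac1{1-y}+\partial_y\mathcal U\bigr)\Bigr),\qquad\mathcal U(0,y)=0,$$
has a solution which is analytic at the origin and has nonnegative coefficients. For $\eta\le1/8$, the series $8\eta B(v/2)$ majorizes $B(4\eta v)$. Also $\mathcal U(t+\Delta,y)$ majorizes $\mathcal U+\Delta\,\partial_t\mathcal U$. By induction, $\mathcal U(8\eta i/L,y)$ majorizes $U_i$ for all $i\le3L$. It remains to take $24\eta$ well inside the domain of convergence. ∎

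### 4.2. The character sum

**Proposition 4.2.** *There is $\epsilon>0$ such that if $a\le b$, $\lambda\vdash ab$ and $L(\lambda)\le\epsilon a^2$, then*
$$\log G(\lambda;a,b)\ \ge\ \sum_{u\in\lambda}\log\frac{a^2}{100\,h_u}\ \ge\ \tfrac12E_{a^2}(\lambda)\ \ge\ |\lambda|.$$

*Proof.* The last two inequalities hold for small $\epsilon$, since $h_u\le2\epsilon a^2$. Let $n=ab\ge1/\epsilon$, $R=b^a$ and $\widehat\chi^\mu=\chi^\mu/f^\mu$. Put
$$Z=\sum_{w\in S_n}\widehat\chi^\lambda(w)\,\widehat\chi^R(w)^2.$$
Then $G(\lambda;a,b)=Z(f^R)^2/\prod h_u$, and $f^R\ge n!/(2b)^n\ge(a/2e)^n$. So it suffices to prove that $Z\ge e^{-n}$.

*Cumulants.* Let $\mu\vdash n$ and $L=L(\mu)$. Let $t_w$ be the product of $t_i$ over the cycle lengths $i$ of $w$, and let $(n)_j$ be the falling factorial. The polynomial in Lemma 4.1, scaled to have constant term 1, is
$$\Phi(t)=\sum_j\frac{(n)_j}{j!}\sum_{w\in S_j}\widehat\chi^\mu(w)\,t_w.$$
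For $t$ as in that lemma, the polynomial $\theta\mapsto\Phi(\theta t_1,\theta^2t_2,\ldots)$ has degree at most $n$ and no zeros in the unit disc. So the coefficients of its logarithm are at most $n$ in modulus.

Write $\log\Phi=\sum_j\frac1{j!}\sum_{w\in S_j}K^\mu(w)t_w$. If $w\in S_j$ has $r$ cycles, its centralizer has order at most $2^jr!$. Cauchy's estimate therefore gives
$$|K^\mu(w)|\le n\,(2/\rho)^j\,L^{j-r}\,r!.\tag{4.1}$$
Moreover $(n)_j\widehat\chi^\mu(w)=\sum_\pi\prod_{B\in\pi}K^\mu(w|_B)$, summed over set partitions $\pi$ of the cycles of $w$.

*Connected terms.* Grouping permutations by their support gives
$$Z=\sum_{j\le n}\Bigl(\frac{n^j}{(n)_j}\Bigr)^2\beta_j,\qquad\beta_j=\frac{(n)_j^3}{j!\,n^{2j}}\sum_w\widehat\chi^\lambda(w)\,\widehat\chi^R(w)^2,$$
where $w$ runs over derangements in $S_j$. Expand each of the three characters in cumulants. By the exponential formula, $\beta_j=[z^j]e^{\Gamma(z)}$ for $j\le n$, where $\Gamma(z)=\sum_{j=2}^n\Gamma_jz^j$. The real number $\Gamma_j$ collects the terms $(w,\pi_1,\pi_2,\pi_3)$ in which the join of the $\pi_i$ has one block.

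In such a term, $w$ has $r\le j/2$ cycles, and the $\pi_i$ have at most $2r+1$ blocks in total. At most $2^jj!/r!$ permutations have $r$ cycles. The sum of $\prod_B|B|!$ over partitions of $r$ objects into $v$ blocks is at most $2^rr!/v!$. So (4.1) gives
$$|\Gamma_j|\le\frac{e^{O(j)}}{n^{2j}}\sum_{r\le j/2}\bigl(L(\lambda)\,b^2\bigr)^{j-r}\,r!^2\sum_{v\le2r+1}\frac{(3n)^v}{v!}\ \le\ n\,e^{O(j)}\epsilon^{j/2}.$$
Define $\beta_j=[z^j]e^{\Gamma(z)}$ for $j>n$ as well. For small $\epsilon$ we have $\sum|\Gamma_j|32^j\le n/10$, and hence $\sum|\beta_j|32^j\le e^{n/10}$.

*A positive main term.* Let $T_1,T_2$ be independent with density $t^ne^{-t}/n!$ on $t>0$, and let $Y=n^2/(T_1T_2)$. For $j\le n$,
$$\mathbb E\,Y^j=\bigl(n^j/(n)_j\bigr)^2\le e^{2j},\qquad\mathbb E[Y^j;\,Y>16]\le16^{j-n}e^{2n}\le16^j\,2^{-n}.$$
Also $\sum_{j>n}|\beta_j|16^j\le2^{-n}e^{n/10}$. Therefore
$$Z\ge\mathbb E\bigl[e^{\Gamma(Y)};\,Y\le16\bigr]-2^{1-n}e^{n/10}\ge\tfrac12e^{-n/10}-2^{1-n}e^{n/10}\ge e^{-n}.\qquad∎$$

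## 5. Shapes with several long rows

### 5.1. Covariants

Fix $h\ge2$. View $X=(X_1,\ldots,X_h)$ as a linear map from $\mathbb C^h$ to $a\times a$ matrices, and let $Q\in SL_h$ act by $(QX)(w)=X(Q^{-1}w)$. A *covariant of width $b$* is an equivariant map $X\mapsto u(X)$ to an $SL_h$-module, whose coordinates are semi-invariants of width $b$. The *spread* of the irreducible module $V_\alpha$ is $\alpha_1-\alpha_h$.

**Lemma 5.1.** *There is $B_h\ge2$ with the following property. Let $a,b\ge B_h$. Let $V$ be irreducible of spread at most $ab/B_h$, with each central element $\zeta$ acting by $\zeta^{-ab}$. Then at a generic $X$, the values of the $V$-valued covariants of width $b$ span $V$.*

*Proof.* It suffices to find one such $X$, and we may argue along a sequence with $a,b\to\infty$ and spread $o(n)$, where $n=ab$.

*A peaked form.* Let $t_1,\ldots,t_q$ be the union of three orthonormal bases in general position. A unitary matrix permuting the lines $\mathbb Ct_j$ is scalar. Indeed, it preserves angles and hence each basis. Two bases leave finitely many candidates modulo scalars, and the third excludes them.

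For some degree $d_0$, choose forms $P_j$ having the same 2-jet as $\langle w,t_j\rangle^{d_0}$ at $t_j$, and zero 2-jet at the other $t_i$. Fix a large $d$, and put
$$P(w)=\sum_j\langle w,t_j\rangle^{d-d_0}P_j(w).$$
Near $t_j$ we have $P(w)=\langle w,t_j\rangle^d+O(|w-t_j|^3)$. On the unit sphere $|P|\le1$, with equality only on the lines $\mathbb Ct_j$. Indeed, at a small angle $\vartheta$ from $t_j$, the $j$-th term is at most $1-c\vartheta^2$ and the others are $O(\vartheta^3)$, uniformly in $d$. Elsewhere all terms tend to $0$ as $d$ grows.

For small $Z\in\mathfrak{sl}_h$, let $\varphi(Z)=\frac1{dq}\sum_j\log P(e^Zt_j)$. Its linear term is a multiple of $\operatorname{tr}Z=0$. On $\mathfrak{su}_h$ its quadratic term is
$$-\frac1{2q}\sum_j\bigl(\|Zt_j\|^2-|\langle Zt_j,t_j\rangle|^2\bigr),$$
which is negative definite.

*The point $X$.* Write $P=\sum l_i^d$ with linear forms $l_i$. Take generalized Clifford matrices $M_i$, so that $M_i^d=I$ and $M_iM_j=e^{2\pi\sqrt{-1}/d}M_jM_i$ for $i<j$. Then $(\sum l_iM_i)^d=P\cdot I$, so some power of $P$ is the determinant of a matrix of linear forms (cf. [BH]). Taking block sums, choose $X$ with $\det X(w)=P(w)^r\,l(w)^{O(1)}$. Here $l$ is a fixed linear form vanishing at no $t_j$.

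Extend the list $t_j$ periodically, and put $D(Q)=\prod_{j\le b}\det X(Qt_j)$. For every $v\in V$ and $Q_0\in SL_h$, the integral $\int_{SU(h)}D(QQ_0)\,Qv\,dQ$ is the value at $X$ of a covariant of width $b$. Given a functional $\xi\ne0$ on $V$, we must choose $v,Q_0$ so that
$$\int_{SU(h)}D(QQ_0)\,\xi(Qv)\,dQ\ne0.\tag{5.1}$$

*Laplace's method.* Let $v$ maximize $|\xi|$ on the $SU(h)$-orbit of a unit highest weight vector, and scale $\xi$ so that $\xi(v)=1$. By the Iwasawa decomposition, $|\xi(Qv)|\le\|Qv\|$ on all of $SL_h$.

In a suitable orthonormal basis, $\psi(Q)=\langle Qv,v\rangle$ is a product of $o(n)$ leading principal minors. Likewise, $\|Qv\|$ is the product of the norms of the corresponding wedge products of columns. So the function $\Xi(Z)=\xi(e^Zv)/\psi(e^Z)$ is holomorphic in a fixed neighborhood of $0$, and
$$\Xi(0)=1,\qquad|\Xi(Z)|\le e^{o(n)|Z|^2}.$$
By the maximum principle and Montel's theorem, $\Xi(Z/\sqrt n)\to1$ locally uniformly.

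Put $\varphi_n(Z)=\frac1n\log\bigl(D(e^ZQ_0)\,\psi(e^Z)\bigr)$. Since $0$ is a nondegenerate critical point of $\varphi$, the inverse function theorem gives $Q_0\to I$ such that $0$ is a critical point of $\varphi_n$. Then $\varphi_n\to\varphi$ near $0$, with all derivatives, and $|D(Q_0)|=e^{o(n)}$.

The integrand in (5.1) is invariant under the center, and is exponentially small in $n$ away from it. Near the identity it equals $D(Q_0)\,e^{n(\varphi_n(Z)-\varphi_n(0))}\,\Xi(Z)$. Rescale $Z$ by $\sqrt n$ and use dominated convergence. The integral is asymptotic to a positive constant times $D(Q_0)\,n^{-(h^2-1)/2}$, which proves (5.1). ∎

### 5.2. Changing the first rows

**Lemma 5.2.** *Let $\mu\vdash ad$ and $\lambda\vdash a(d+b)$ agree below row $h$. Suppose that $a,b\ge B_h$ and $(\lambda_1-\lambda_h)+(\mu_1-\mu_h)\le ab/B_h$. Then*
$$G(\lambda;a,d+b)\ \ge\ (ab)^{-h^2}\,G(\mu;a,d).$$

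*Proof.* Let $\alpha,\beta$ be the first $h$ rows of $\lambda,\mu$. Consider semi-invariants which, for every $j>h$, have degree $\lambda_j$ in $X_j$ and are invariant under $X_j\mapsto X_j+tX_i$ for $i<j$. Then $G(\mu;a,d)$ is the dimension of the space of $SL_h$-equivariant maps $\phi$ to $V_\beta^*$ whose coordinates are such semi-invariants of width $d$. The same holds for $\lambda$ and $V_\alpha^*$.

Choose an irreducible $V$ with a nonzero equivariant pairing $\star:V\otimes V_\beta^*\to V_\alpha^*$. Lemma 5.1 applies to $V$. It gives covariants $u_1,\ldots,u_{\dim V}$ of width $b$ whose generic values form a basis. By irreducibility, $V\star v=0$ implies $v=0$. So the linear map $\phi\mapsto(u_i\star\phi)_i$ is injective. Finally, $\dim V\le(ab)^{h^2}$. ∎

**Proposition 5.3.** *For each $h\ge1$ there is $A_h$ such that the following hold.*

*(1) Let $\lambda=\sigma+(t^h)\vdash ab$ be non-exceptional, with $\min\{a,b\}^2\ge A_h(|\sigma|+1)$. Let $d=\lceil C_1\sqrt{|\sigma|+4}\,\rceil$. Then $G(\lambda;a,b)\ge1$ and $G(\lambda;a,b)\ge(ab)^{-h^2}G_d[\bar\sigma]$.*

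*(2) Let $h\ge2$, $a\ge A_h$, $b\ge A_ha$ and $th=ab$. Then $\log G((t^h);a,b)\ge\frac12D\log(b/a)$, where $D=a$ for $h=2$ and $D=a^2$ for $h\ge3$.*

*Proof.* (1) For $h=1$, use (2.4) and Proposition 3.3. For $h\ge2$, let $\nu=\bar\sigma+(4)$ if $\bar\sigma\in\mathcal X$, and $\nu=\bar\sigma$ otherwise. Then $\mu=(ad-|\nu|,\nu)$ agrees with $\lambda$ below row $h$, and $G(\mu;a,d)\ge G_d[\nu]\ge1$. Both spreads are at most $ad$, so Lemma 5.2 applies once $A_h$ is large.

(2) Let $d=\lfloor b/2B_h\rfloor$ and $R=d^a$. Semi-invariants of width $d$ in two matrices form a space of dimension $\sum(c^R_{\alpha\beta})^2=\binom{a+d}{a}\ge(d/a)^a$.

For three matrices the dimension is $\sum(c^R_{\alpha\beta\gamma})^2$. Apply the Cauchy–Schwarz inequality to
$$s_R(1^{3a})=\sum c^R_{\alpha\beta\gamma}\,s_\alpha(1^a)\,s_\beta(1^a)\,s_\gamma(1^a).$$
Weyl's formula gives $s_R(1^{3a})\ge(1+d/3a)^{2a^2}$, and so by the Cauchy identity
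$$\sum(c^R_{\alpha\beta\gamma})^2\ \ge\ s_R(1^{3a})^2\Big/\binom{ad+3a^2}{3a^2}\ \ge\ e^{-3a^2}\Bigl(1+\frac d{3a}\Bigr)^{a^2}.$$

In either case, some $\mu$ with at most $\min\{h,3\}$ rows has $G(\mu;a,d)\ge(ab)^{-O(1)}(d/100a)^D$. Apply Lemma 5.2 to $\mu$ and $(t^h)$. The losses are absorbed for large $A_h$. ∎

## 6. Bounds for general shapes

Throughout this section $N=\ell^2$, the side $\ell$ is large, and $G(\sigma)=G(\sigma;\ell,|\sigma|/\ell)$. With $\epsilon$ from Proposition 4.2, put
$$H=\lceil8/\epsilon\rceil,\qquad\delta=\frac{\epsilon}{2H},\qquad A=\max\{C_1^2,A_1,\ldots,A_H\},\qquad\eta=\frac{\delta^2}{400A}.$$
A column is *tall* if its height exceeds $H$. Let $t_i$ be the number of columns of $\lambda$ of height $i$.

### 6.1. Filling the rectangle

To use (2.4), we must know that the columns we do not use give a nonzero coefficient.

**Lemma 6.1.** *There is $c_2>0$ such that $G(\lambda)\ge1$ for all large $\ell$, all $m\ge\ell$, and all non-exceptional $\lambda\vdash\ell m$ with $\lambda_1'\le c_2N$.*

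*Proof.* We use induction on $m$. If $\lambda_1\le\epsilon N$, apply Proposition 4.2.

Suppose there are at least $\epsilon N/2$ tall columns. Take $\lfloor\epsilon N/4\rfloor$ of them and trim modulo $\ell$. This piece and its complement both have size at least $N$. Apply Proposition 4.2 to the piece and induction to the complement.

Otherwise $t_h\ge\delta N$ for some $h\le H$. Set aside the columns of height $h$. If $h=1$, also set aside four columns of height at least 2, or all of them if there are fewer. Let $H'=\lceil2/(\epsilon\eta)\rceil$.

Suppose the remaining columns taller than $H'$ have total size at least $2\eta N$. Trim them modulo $h$, and add fewer than $\ell$ columns of height $h$ to reach a size $\ell b$. For small $c_2$ we have $b\ge\eta\ell$. This piece has at most $c_2N$ rows and at most $\min\{\epsilon N/2,\ \ell b/H'\}+\ell$ columns. Both numbers are at most $\epsilon\min\{b,\ell\}^2$. So Proposition 4.2 applies, and we remove this piece.

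Next fix a large constant $b_0$ divisible by $H'!$. For each height $i\le H'$ with $i\neq h$, remove pieces $(t^i)\vdash\ell b_0$ for as long as possible. Their coefficients are positive by Proposition 5.3(1).

What remains is $\sigma+(t^h)$, with $t\ge\delta N/2$ and $|\sigma|\le3\eta N$. It is non-exceptional because of the columns set aside. Proposition 5.3(1) applies to it, and (2.4) completes the proof. ∎

### 6.2. Products of highest weight vectors

Inequality (2.4) retains only one factor of a product. The next lemma gains from all of them.

**Lemma 6.2.** *Fix $\gamma>0$. For finitely many positive integers $p$, let $V_p$ be a space of polynomials of degree at most $D_p$ in $x_1,\ldots,x_{D_p}$, with $\dim V_p\ge e^{\gamma D_p}$. Then the span $V$ of the products of one element from each $V_p$ satisfies*
$$\log\dim V\ \gtrsim_\gamma\ \sum_pD_p/p.$$

*Proof.* Let $S_p$ be the set of leading exponents of $V_p$ in a fixed monomial order. Then $|S_p|=\dim V_p$ and $\dim V\ge|\sum S_p|$.

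To *compress* a set along a coordinate, replace each fiber in that direction by an initial segment of $\{0,1,\ldots\}$ of the same size. Nonempty finite sets of integers satisfy $|I+J|\ge|I|+|J|-1$. So compressing all $S_p$ at once does not increase $|\sum S_p|$, as in [BL]. It also does not increase degrees or introduce new variables. We may therefore assume that every $S_p$ is a lower order ideal.

Let $I_p$ be a largest support of an element of $S_p$. Then $|S_p|\le\sum_{i\le|I_p|}\binom{D_p}{i}^2$, so $|I_p|\gtrsim_\gamma D_p$. Since $S_p$ contains $\{0,1\}^{I_p}$, the sumset contains a box with sides $n_x=\#\{p:x\in I_p\}$. Finally,
$$\sum_x\log(1+n_x)\ \ge\ \frac12\sum_x\ \sum_{p:\,x\in I_p}\frac1p\ =\ \frac12\sum_p\frac{|I_p|}p.\qquad∎$$

### 6.3. Proof of Theorem 1.1(a)

Take $c$ small in terms of the constants above. By Lemma 6.1, it suffices to prove $\log G(\lambda)\gtrsim\Lambda(\lambda)$ for large $k$. For $k\le N/C_1^2$, this follows from Proposition 3.3 and Lemma 2.1. For $\lambda_1\le\epsilon N$, it follows from Proposition 4.2. So assume that $k>N/C_1^2\ge8\eta N$ and $\lambda_1>\epsilon N$.

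By Lemma 6.1 and (2.4), if $\lambda=\sigma+\pi$ with $\ell$ dividing $|\sigma|$, then
$$G(\lambda)\ge G(\sigma)\quad\text{whenever $\pi$ is non-exceptional and }|\pi|\ge\delta N/2.\tag{6.1}$$

Write $\widetilde E(\mu)=E_N((\mu_3,\mu_4,\ldots))$. We claim that
$$E_N(\mu^\circ)\asymp\widetilde E(\mu)\quad\text{if }\mu_1'\le cN\text{ and }|\bar\mu|\ge\eta N.\tag{6.2}$$
Indeed, the two sums coincide unless $L(\bar\mu)\le cN$. In that case both are $\gtrsim N$, and they differ by $O(N)$ by (2.2).

Let $\tau$ consist of the tall columns of $\lambda$. By (2.1), (2.2) and (6.2), it suffices to show that $\log G(\lambda)$ dominates, up to a constant, each of
$$\widetilde E(\tau)+\ell\log\Bigl(2+\frac{|\tau|}N\Bigr),\qquad\widetilde E\bigl((t_i^{\,i})\bigr)+\ell\log\Bigl(2+\frac{t_i}N\Bigr)\quad(2\le i\le H).\tag{6.3}$$
Here $\widetilde E((t_i^{\,i}))$ is zero for $i=2$, and is $O(N\log(2+t_i/N))$ for $i\ge3$.

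*Heights with $t_i\ge3AN$.* Let $t$ be the largest multiple of $\ell$ not exceeding $t_i/2$. Apply (6.1) and Proposition 5.3(2) to $(t^i)$. This handles the $i$-th term of (6.3). The remaining terms are treated in two cases.

*Case 1: $|\tau|<4N$.* There are fewer than $\epsilon N/2$ tall columns, so $t_h\ge\delta N$ for some $h\le H$. Let $\pi$ consist of $\tau$ and the columns of all heights $2\le i\le H$ with $t_i<3AN$. We must show that $\log G(\lambda)\gtrsim\ell+\widetilde E(\pi)$.

Split $\pi$ into $O(1)$ groups of size at most $\eta N$. By (2.1), some group $\sigma$ has $\widetilde E(\sigma)\gtrsim\widetilde E(\pi)$. Add columns of $\lambda$ of height at least 2 until $|\bar\sigma|\ge\eta N$. Then trim the complement modulo $h$, and add the discarded columns to $\sigma$. Now $|\sigma|\le4\eta N$ and $|\sigma|\equiv\ell m\pmod h$.

Choose $b\equiv m\pmod h$ between $\delta\ell/8$ and $\delta\ell/4$. Complete $\sigma$ to $\sigma+(t^h)\vdash\ell b$ using unused columns of height $h$. The complement retains at least $\delta N/2$ such columns, and has $\gtrsim N$ cells below its first row. So (6.1) applies. By Propositions 5.3(1) and 3.3, Lemma 2.1 and (6.2),
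$$\log G(\lambda)\ \gtrsim\ \ell+\widetilde E(\sigma)\ \gtrsim\ \ell+\widetilde E(\pi).$$

*Case 2: $|\tau|\ge4N$.* Cut $\tau$ from the left into blocks $\tau^1,\ldots,\tau^M$ of $r=\lfloor\epsilon N/4\rfloor$ columns, the last possibly shorter. Let $y_p$ be the largest height in $\tau^p$, and $y_{M+1}=0$. Note that $|\tau^1|\ge N$.

Trim the complement of $\tau^1$ in $\lambda$ modulo $\ell$, and add the discarded columns to $\tau^1$. If the complement is now exceptional, move its columns of height at least 2 as well, with fewer than $\ell$ columns of height 1 to restore divisibility. Proposition 4.2, (2.1) and (6.1) give
$$\log G(\lambda)\ \gtrsim\ E_N(\tau^1)\ \gtrsim\ |\tau^1|\ \gtrsim\ N+Ny_2.\tag{6.4}$$
This handles the terms of (6.3) with $t_i<3AN$.

Call $p\in[2,M]$ *good* if $y_{p+1}\ge y_p/2$. Trim each good block modulo $\ell$. Its size is then at least $N$, and lies between $\epsilon D_p/16$ and $D_p$, where $D_p=Ny_p$. Its highest weight vectors involve only the entries of $X_1,\ldots,X_{y_p}$. By Proposition 4.2, they satisfy the hypotheses of Lemma 6.2 with $\gamma=\epsilon/16$. The complement of all these blocks contains $\tau^1$, so (6.1) gives
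$$\log G(\lambda)\gtrsim N\sum_{p\ \mathrm{good}}y_p/p.$$
For the other $p$ we have $y_{p+1}\le y_p-y_{p+1}$, so these $y_{p+1}$ sum to at most $y_2$. With (6.4), we obtain
$$\log G(\lambda)\ \gtrsim\ E_N(\tau^1)+2Ny_2+N\sum_{p=2}^M\frac{y_{p+1}}{p-1}.$$

The right side is at least $E_N(\tau)$, by (2.1) and by (2.2) applied to each row of $\tau^2+\cdots+\tau^M$. It is also $\gtrsim|\tau^1|+N\log M\gtrsim N\log(2+|\tau|/N)$, since $|\tau|\le M|\tau^1|$. This handles the first term of (6.3). ∎

### 6.4. Proof of Theorem 1.1(b)

Keep the constant $c$ from §6.3. We may assume that $cn<\lambda_1'\le\lambda_1$, where $n=m^2$.

Let $\mu^\bullet$ denote $\mu$ with its first row and first column deleted. If $|\mu|\le n$ and $\mu_1'\gtrsim n$, then
$$E_n(\mu^\circ)\asymp E_n(\mu^\bullet).\tag{6.5}$$
Indeed, either the two shapes coincide, or both sums are $\gtrsim n$ and they differ by $O(n)$.

Let $\theta=c^2/4$. Mark all columns taller than $1/\theta$, and mark $\lceil\theta t_i\rceil$ columns of each height $i\le1/\theta$. Fix a large constant $b_0$ divisible by all such $i$. Start from the side $a=m$. While some height has $2ab_0$ unmarked columns, use them to fill an $a\times b_0$ strip and an $(a-b_0)\times b_0$ strip. By Proposition 5.3(1) and (2.4), we may then pass to the side $a-b_0$.

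We end with $\sigma\vdash a^2$, where $a^2>cn$. It has between $\theta cn$ and $2\theta n+O(m)\le ca^2$ columns. So part (a) applies to $\sigma'$, and by (6.5),
$$\log G(\lambda;m,m)\ \ge\ \log G(\sigma';a,a)\ \gtrsim\ m+E_n(\sigma^\bullet).$$
The columns of $\lambda^\bullet$ split into $\lceil1/\theta\rceil$ submultisets of $\sigma^\bullet$. Hence $E_n(\sigma^\bullet)\gtrsim E_n(\lambda^\bullet)\asymp E_n(\lambda^\circ)$, by (2.1) and (6.5). Decreasing $c$ once more completes the proof of Theorem 1.1. ∎

### 6.5. Proofs of Theorem 1.2 and Corollary 1.4

The first claim of Theorem 1.2 follows from Theorem 1.1 and Lemma 2.1. For the second, (2.7) gives the upper bound, and we prove the lower bound.

*Suppose $(\log f^{\bar\lambda})/n\to\infty$.* We have $\log f^{\bar\lambda}\le E_n(\lambda)$. By (2.1) and (2.2), $E_n$ changes by $O(n)$ if we delete the first row, or $O(1)$ columns, or any number of columns of bounded height. Likewise $E_n(\kappa)=E_s(\kappa)+O(n)$ when $|\kappa|\lesssim s\le n$. So the reduction in §6.4 lets us assume that $\lambda_1'\le cn$.

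Now follow the proof of Lemma 6.1. Its inductive case cannot occur for a square. One of the pieces produced there contains all but $O(1)$ of the columns taller than $H'$. If that piece is covered by Proposition 4.2, then $\log g\ge E_n(\lambda)-O(n)$. Otherwise it is the last piece $\sigma+(t^h)$, and the hook-length formula gives $\log f^{\bar\sigma}\ge E_n(\lambda)-O(n)$. Propositions 5.3(1) and 3.3 then finish this case.

*Suppose $(\log f^{\bar\lambda})/n\to0$.* If $k\le n/C_1^2$, apply Proposition 3.3. Otherwise $k\asymp n$, and Lemma 2.1 gives first $|\lambda^\circ|=o(n)$ and then $|\lambda^\circ|=o(\log f^{\bar\lambda})$. By the same lemma, $\log f^\nu\sim\log f^{\bar\lambda}$ whenever $|\nu|\asymp n$ and $\nu^-$ is $\lambda^\circ$ or its conjugate. Let $\theta>0$ be a small constant.

If the longest line of $\bar\lambda$ is a row, let $\sigma$ consist of all columns of height at least 3 and $\lfloor\theta n\rfloor$ columns of height 2. Add one column of height 1 if needed to make $|\sigma|\equiv n\pmod2$. Complete it to $\sigma+(t,t)\vdash mb$, where $b\equiv m\pmod 2$ and $mb\sim k/2$. The complement has two long rows, so its coefficient is positive by (1.1). Now apply (2.4) and Propositions 5.3(1) and 3.3.

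If the longest line is a column, remove columns of height 1 to reach a smaller square in which the first row has length $\sim\theta n$. Conjugate the shape, and apply Proposition 3.3. This proves Theorem 1.2.

For the corollary, $g((n-k,\nu),\mu,\mu)\ge G_d[\nu]$. As in [PP], this follows from the monotonicity property for general triples [Man], by adding the triples $((|\alpha|),\alpha,\alpha)$ for the two parts $\alpha$ of $\mu$ outside its Durfee square. Now use Theorem 1.1(b) and Lemma 2.1. ∎

## 7. Final remarks

**7.1.** For non-square rectangles, Theorem 1.1 leaves open the shapes with between $c\ell^2$ and $\ell^2$ rows. The formula must change in that range, since $\lambda=(t^{\ell^2})$ gives the coefficient 1 for every $t$. We have not computed $c$ or $\ell_0$. In particular, we do not reach the threshold $m\ge7$ in the conjecture of [Zhao].

**7.2.** Theorem 1.2 does not give the base of the exponent when $\log f^{\bar\lambda}=O(\sqrt k)$ or $\log f^{\bar\lambda}\asymp n$. The first exclusion is necessary, as two-row shapes show. It would be interesting to find the base at the second scale, already for three equal rows.

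**7.3.** The threshold $k=\ell^2/4$ in Theorem 1.3 was predicted in the physics literature, for the count of all invariants of several matrices; see [BY]. The theorem establishes it for individual isotypic components.

**7.4.** Several of our tools come from earlier work. Cutting $\lambda$ into columns and reassembling it follows [IP]. The character sum in Section 4 is also the starting point of [Slo]. Cumulants of characters appear in [RS], and the recursion in Lemma 4.1 is the classical Darboux–Crum transformation. The pairing in Lemma 5.2 is a transvectant, and leading exponents are used in Lemma 6.2 as in [KK].
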